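\documentclass[12pt,fleqn]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\numberwithin{equation}{section}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Proposition}{Proposition}[section]

\begin{document}
\title{Lyapunov Exponents and the Spectral Transition\\ for Wannier--Stark Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
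We study the operator $-d^2/dx^2-Fx+V$, where $V$ is a periodic measure. It describes an electron in a ring driven by a linearly increasing flux, the deterministic system for which unitary Anderson models are a random substitute. We prove that, for almost all fields and energies, solutions grow and decay at exactly the rate predicted by random phases. For almost every $F$ there is absolutely continuous spectrum if and only if $V\in H^{-1/2}$. For the Kronig--Penney model with coupling $\lambda\ne0$ the spectrum is purely singular for almost every $F$, and purely singular continuous for almost every $F>\lambda^2/2$. After adding a generic smooth periodic potential, which may be arbitrarily small, it is pure point for almost every $F<\lambda^2/2$. The same transition occurs for every periodic measure with atoms.
\end{abstract}

\section{Introduction}

An electron in a thin ring, threaded by a magnetic flux that grows linearly in time, is accelerated by a constant electric field. It climbs the ladder of energy levels by Zener transitions, and between two transitions it acquires a large dynamical phase. Gefen and Thouless \cite{gt} and Blatter and Browne \cite{bb} argued that these phases act like random variables, so that interference can stop the acceleration. Replacing them by independent random variables, and the transition amplitudes by a constant $t$, leads to the unitary Anderson model \cite{bhj}. For uniformly distributed phases its Lyapunov exponent is $\ln(1/t)$ per site \cite{j}. Localization for this model was proven in \cite{hjs}, and Hamza and Stolz \cite{hs} determined where the Lyapunov exponent is positive for every distribution of the phases.

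The ring itself contains no such randomness. Its quasi-energy operator is the Wannier--Stark operator
\be\label{H}
H=-\frac{d^2}{dx^2}-Fx+V\quad\mbox{on } L^2(\R),
\ee
with $F>0$ and $V$ of period one. For sufficiently regular $V$ the Zener reflections die out quickly and the spectrum is absolutely continuous, see \cite{ck2} and the references there. Perelman \cite{p1} showed that the absolutely continuous spectrum still fills the real line for $V\in L^1\cap H^{-1/2}$, and constructed rougher potentials with purely singular spectrum \cite{p2}. For the much more singular $\delta'$-interactions the reflections become total, and there is no absolutely continuous spectrum \cite{ael,ex}.

Between these regimes lies the Kronig--Penney potential
\be\label{KP}
V=\lambda\sum_{n\in\Z}\delta(x-n).
\ee
Ao \cite{ao} predicted that here the spectrum changes from pure point at small fields to continuous at large fields, see also \cite{bu}. Such a transition is known when the couplings at different sites are independent random variables \cite{dss}. Frank and Larson \cite{fl} located it at $F=\lambda^2/2$, where $\lambda^2$ is the variance. For the periodic potential (\ref{KP}) they proved that, if $F\in\pi^2\mathbb{Q}$, the spectrum is absolutely continuous away from a discrete set. To our knowledge, the spectral type has remained open for all other fields.

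The main goal of this paper is to treat almost all fields, for every periodic measure $V$. We show that the random phase prediction for the Lyapunov exponent is exact (Theorem~\ref{lyap}). It follows that $H^{-1/2}$ is the precise borderline for absolutely continuous spectrum. If $\Lambda$ is the sum of the squared atoms of $V$ in one period, then $H$ has no eigenvalues for almost every $F>\Lambda/2$ (Theorem~\ref{every}). If a generic smooth periodic function is added to $V$, we determine the spectral type completely and find a transition from pure point to singular continuous spectrum at $F=\Lambda/2$ (Theorem~\ref{generic}). We do not prove pure point spectrum on the whole line without this added function. For (\ref{KP}) itself we prove it on the half-line, for almost every boundary condition.

In Section~\ref{zener} we reduce the eigenvalue equation to a product of transfer matrices of unitary Anderson type, with reflection amplitudes of size $l^{-1/2}$ and phases that are cubic in $l$. Reductions of this kind appear in \cite{bu,p1,p2,fl}. We give a proof because we need general measures and the exact dependence of the phases on $F$ and $E$.

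The main difficulty is that all these phases are generated by two parameters, so the martingale methods used for decaying random potentials \cite{kls} do not apply. Section~\ref{growth} uses only the fourth moment of cubic Weyl sums. Analyticity gives the mean growth rate, as in Herman's method \cite{he} and the Szeg\H{o} theory \cite{s}. A second order expansion, taken from the theory of rough paths \cite{ly} and organized as in \cite{ck}, shows that this mean is not carried by rare energies. Different length scales then contribute at different frequencies in the energy variable, and Littlewood--Paley theory gives a law of large numbers.

In Section~\ref{noeig} we exclude eigenvalues by applying Harnack's inequality along a hypothetical eigenvalue curve $E(F)$. In Section~\ref{average} we prove a substitute for spectral averaging \cite{sw} that applies to periodic perturbations of mean zero, which neither decay nor have a sign. It starts from the Birman--Solomyak formula \cite{bs}. The idea of confining the continuous spectrum to a null set that does not depend on the perturbation is due to Howland \cite{ho}.

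\section{The Model}\label{model}

Let $V$ be a real Radon measure on $\R$ of period one. We write $\|V\|$ for its total variation over a period and put
\[
v_m=\int_{[0,1)}e^{-2\pi imx}\,dV(x),\qquad \Lambda=\sum_{x\in[0,1)}V(\{x\})^2 .
\]
Shifting the energy, we assume $v_0=0$. The condition $V\in H^{-1/2}$ means $\sum_{l\ge1}|v_l|^2/l<\infty$. By Wiener's theorem,
\be\label{wiener}
\lim_{N\to\infty}\frac1N\sum_{l=1}^N|v_l|^2=\Lambda .
\ee

A \emph{solution} is a non-zero real continuous function $\psi$ with
\be\label{eq}
-\psi''-Fx\psi+V\psi=E\psi
\ee
in the sense of distributions. At an atom of $V$, $\psi'$ denotes the mean of the two one-sided derivatives. We refer to \cite{et} for the Weyl theory of such equations. Both endpoints are in the limit point case (for $+\infty$ see the remark after Lemma~\ref{cell}), so (\ref{H}) defines a self-adjoint operator $H=H(F,V)$. The Bloch fibers of $e^{-2\pi iH/F}$ are unitarily equivalent to the monodromy operator of the ring Hamiltonian $(-i\,d/dx+Ft)^2+V$. Thus $H$ and the monodromy operator have the same spectral types.

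Since $V$ is infinitesimally form bounded, the restriction of $H$ to a left half-line has discrete spectrum. For each $E$ there is a solution $\psi_E$, unique up to a factor, that is square integrable at $-\infty$. By the usual Agmon estimate, it decays there faster than any exponential, together with its derivative. The spectrum of $H$ is simple, and there is a spectral measure $\rho$ such that $f(H)$ has the kernel $\int f(E)\psi_E(x)\psi_E(x')\,d\rho(E)$ for bounded $f$ of compact support.

Let $\|\cdot\|_X$ be the norm of $L^2(0,X)$. A solution $\psi$ is \emph{subordinate} if $\|\psi\|_X/\|\tilde\psi\|_X\to0$ as $X\to\infty$ for every linearly independent solution $\tilde\psi$. A measure has \emph{exact dimension} $d$ if it is carried by a set of Hausdorff dimension $d$ and vanishes on all sets of smaller dimension. We use the following form of subordinacy theory \cite{gp,gi,ss,jl,djls}. Its proofs rest on variation of constants and apply to measures without change.

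\begin{Theorem}\label{sub}
\begin{enumerate}[\upshape (i)]
\item The singular part of $\rho$ is carried by the energies at which $\psi_E$ is subordinate. The energies without a subordinate solution form an essential support of the absolutely continuous part.
\item Let $0<d\le1$. Suppose that for $\rho$-almost every $E$ one has $\|\psi_E\|_X^4=X^{d+o(1)}$, and $\|\psi\|_X^4=X^{2-d+o(1)}$ for the solutions $\psi$ independent of $\psi_E$. Then $\rho$ has exact dimension $d$.
\end{enumerate}
The same holds on the half-line $(0,\infty)$, with $\psi_E$ the solution that satisfies the boundary condition.
\end{Theorem}

In (ii), the Jitomirskaya--Last inequality gives $|m_+(E+i\epsilon)|=\epsilon^{d-1+o(1)}$ for the Weyl function belonging to the boundary condition of $\psi_E$. The corresponding function $m_-$ has a pole at $E$. So the trace $(m_+m_--1)/(m_++m_-)$ of the Weyl matrix has the same size as $m_+$, and the half-line argument carries over to the line.

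\section{The Main Results}\label{results}

Let $\cW$ be the space of real periodic functions $W$ of mean zero whose Fourier coefficients are $O(m^{-2})$. Adding such a function to $V$ changes neither $\Lambda$ nor the condition $V\in H^{-1/2}$. Define
\[
R_\psi(x)^2=x^{1/2}\psi(x)^2+x^{-1/2}\psi'(x)^2,\qquad
\Gamma(x)=\frac1{4F}\sum_{1\le l\le\sqrt x}\frac{|v_l|^2}{l}.
\]
By (\ref{wiener}), $\Gamma(x)=(\frac{\Lambda}{8F}+o(1))\ln x$. We will see that, up to a bounded term, $\Gamma$ is the sum of $\ln(1/t_l)$ over the Zener transmission amplitudes $t_l$. This is the growth that independent uniform phases would produce.

\begin{Theorem}\label{lyap}
For almost every $F>0$ there is a Borel set $\cN_F\subset\R$ of Lebesgue measure zero such that, for all $E\notin\cN_F$ and all $W\in\cW$, equation (\ref{eq}) with potential $V+W$ has the following properties as $x\to\infty$.
\begin{enumerate}[\upshape (i)]
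\item If $V\in H^{-1/2}$, then $\ln R_\psi(x)$ is bounded for every solution $\psi$.
\item If $V\notin H^{-1/2}$, then there is a solution with $\ln R_\psi(x)/\Gamma(x)\to-1$. For all solutions independent of it, $\ln R_\psi(x)/\Gamma(x)\to1$.
\end{enumerate}
\end{Theorem}

The next result concerns a fixed potential, with no parameter other than the field.

\begin{Theorem}\label{every}
\begin{enumerate}[\upshape (i)]
\item For almost every $F>0$, the absolutely continuous spectrum of $H(F,V)$ is $\R$ if $V\in H^{-1/2}$, and is empty otherwise.
\item For almost every $F>\Lambda/2$, $H(F,V)$ has no eigenvalues.
\end{enumerate}
\end{Theorem}

To say what a generic periodic background is, let
\be\label{W}
W(x)=\sum_{m\ge1}\bigl(s_m\cos2\pi mx+s'_m\sin2\pi mx\bigr),
\ee
where the coefficients are independent, have absolutely continuous distributions, and are almost surely $O(m^{-2})$. For example, they may be uniform on $[-\epsilon e^{-m},\epsilon e^{-m}]$. Then $W$ is analytic and as small as we like.

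\begin{Theorem}\label{generic}
For almost every $F>0$ and almost every $W$, the spectrum of $H(F,V+W)$ is $\R$ and is
\begin{enumerate}[\upshape (i)]
\item purely absolutely continuous, if $V\in H^{-1/2}$;
\item purely singular continuous, with spectral measure of exact dimension $1-\frac{\Lambda}{2F}$, if $V\notin H^{-1/2}$ and $F>\Lambda/2$;
\item pure point, with $R_\psi(x)=x^{-\Lambda/(8F)+o(1)}$ for every eigenfunction $\psi$, if $F<\Lambda/2$.
\end{enumerate}
The same holds with $W=0$ on the half-line $(0,\infty)$, for almost every $F$ and almost every boundary condition.
\end{Theorem}

Since $\Lambda=\lambda^2$ for the potential (\ref{KP}), we obtain the following.

\begin{Corollary}
The Kronig--Penney model with $\lambda\ne0$ has purely singular spectrum for almost every $F>0$, and purely singular continuous spectrum for almost every $F>\lambda^2/2$. For almost every $F<\lambda^2/2$, adding the periodic potential (\ref{W}) almost surely gives dense pure point spectrum.
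\end{Corollary}

By the result of \cite{fl} on $F\in\pi^2\mathbb{Q}$, a dense set of fields has to be excluded. Theorems~\ref{lyap} and \ref{every}(i) are proven in Section~\ref{growth}, Theorem~\ref{every}(ii) in Section~\ref{noeig}, and Theorem~\ref{generic} in Section~\ref{average}.

\section{Transfer Matrices}\label{zener}

In this section $(F,E)$ varies in a compact subset of $(0,\infty)\times\R$. Constants depend on this set and on a bound for $\|V\|$, and $l\ge l_0$ is large. For large $x$ put
\[
k=\sqrt{Fx+E},\qquad \xi=\frac{2k^3}{3F},\qquad
u=\tfrac12e^{-i\xi}\bigl(k^{1/2}\psi-ik^{-1/2}\psi'\bigr).
\]
Then $\xi'=k$, $dx=2k\,dk/F$, $|u|\asymp R_\psi$, and
\be\label{square}
\psi=2k^{-1/2}\,\mathrm{Re}(ue^{i\xi}),\qquad (\psi^2)'=-4\,\mathrm{Im}(u^2e^{2i\xi}).
\ee
Equation (\ref{eq}) becomes
\be\label{ueq}
u'=\frac V{2ik}\bigl(u+e^{-2i\xi}\bar u\bigr)+\frac F{4k^2}e^{-2i\xi}\bar u .
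\ee
We write this as $\mathbf u'=A\mathbf u$, where $\mathbf u=(u,\bar u)^T$. Its propagator lies in $SU(1,1)$. We use the same boldface notation for other complex numbers, and put
\[
B(\alpha)=\begin{pmatrix}0&\alpha\\ \bar\alpha&0\end{pmatrix}.
\]

The $l$-th Fourier mode of $V$ is resonant at $k=\pi l$. We therefore divide the half-line into the cells
\[
\cC_l=\{x:|k(x)-\pi l|\le\pi/2\},\qquad\mbox{and set}\qquad p_l=\int_{\cC_l}\psi^2\,dx .
\]
The cell $\cC_l$ has length comparable to $l$, and $\xi''\asymp1/l$ on it. By van der Corput's second derivative test \cite{zy}, the sum of $e^{2i\xi(x+n)}$ over the integers $n$ with $x+n$ in an interval $I\subset\cC_l$ is $O(\sqrt l)$. Summing by parts and integrating over $x\in[0,1)$, we get
\be\label{vdc}
\Bigl|\int_If e^{\pm2i\xi}\,dP\Bigr|\le C\sqrt l\,\|P\|\,\bigl(\sup_I|f|+\operatorname{Var}_If\bigr)
\ee
for every periodic complex measure $P$. The same argument allows an additional factor $q(x,k(x))$, if $q$ is periodic in its first variable and $q$, $\partial_kq$ are bounded.

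It suffices to prove the next two results for smooth $V$. Indeed, mollification does not increase $\|V\|$, the solutions converge locally uniformly, and their derivatives converge boundedly away from the atoms.

\begin{Lemma}\label{cell}
For $x,x'\in\cC_l$ we have $|u(x)-u(x')|\le Cl^{-1/2}|u(x)|$ and $p_l\asymp|u(x)|^2$. This remains true for potentials $V+cg$, where $g$ is a fixed real trigonometric polynomial of mean zero and $c$ is a real smooth function with $\|c\|_\infty+\|c'\|_1\le C$.
\end{Lemma}

\begin{proof}
Since $\int_{\cC_l}\|A\|\le C$, all values of $|u|$ on $\cC_l$ are comparable. The primitive $P(x)=\int_{x'}^xA$ is $O(l^{-1/2})$. For the off-diagonal entries this is (\ref{vdc}), and for the diagonal ones it holds because $V$ and $g$ have mean zero. Now use $\mathbf u(x)-\mathbf u(x')=P(x)\mathbf u(x)-\int_{x'}^xPA\mathbf u$. The claim about $p_l$ then follows from (\ref{square}).
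\end{proof}

The Wronskian of two solutions is constant and bounded by $C|u||\tilde u|$, so independent solutions cannot both be square integrable at $+\infty$. Also, if $\varphi$ is a smooth cutoff spread over $n$ consecutive cells with $l\gg n^2$, then $\|(H-E)\varphi\psi\|\le Cn^{-1}\|\varphi\psi\|$. Hence $\sigma(H)=\R$, on the line and on the half-line.

Fix a real even $\chi\in C_c^\infty(-1,1)$ that equals one near zero. For $l\ge1$ and $s=k-\pi l\in[-\pi/2,\pi/2]$ let
\[
\tau=s\Bigl(1+\frac{2s}{3\pi l}\Bigr)^{1/2},\qquad \chi_l(k)=\chi(\tau)\frac{d\tau}{dk}.
\]
We put $\chi_l(k)=0$ for all other $k$ and for $l\le0$. Note that $\chi_l(\pi l)=1$. The variable $\tau$ is chosen so that
\be\label{phase}
2\pi lx-2\xi=\Phi_l-\frac{2\pi l}F\tau^2,\qquad
\Phi_l=\frac1F\Bigl(\frac23\pi^3l^3-2\pi lE\Bigr).
\ee
Finally, summing the terms $m$ and $-m$ together, define
\be\label{sigma}
\sigma_l=\frac14\int_{\pi l-\pi/2}^{\pi l+\pi/2}\sum_{m\in\Z}\frac{1-\chi_m(k)^2}{\pi m-k}\,|v_m|^2\,\frac{dk}k .
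\ee
These real numbers depend on $V$ only.

\begin{Proposition}\label{reduction}
We have $\sigma_l=O(1/l)$. There are real linear maps $\psi\mapsto w_l\in\C$ and matrices $\cM_l\in SU(1,1)$ such that $\mathbf w_{l+1}=\cM_l\mathbf w_l$,
\be\label{Ml}
\cM_l=\diag\bigl(e^{i\sigma_l/F},e^{-i\sigma_l/F}\bigr)\exp B\Bigl(\frac{v_l}{\sqrt{2Fl}}\,e^{i\Phi_l-3\pi i/4}\Bigr)+O(l^{-5/4}),
\ee
and
\be\label{step}
\int_{\pi l-\pi/2}^{\pi l}|u-w_l|\,dk+\int_{\pi l}^{\pi l+\pi/2}|u-w_{l+1}|\,dk\le Cl^{-3/4}|w_l| .
\ee
In particular, $p_l\asymp|w_l|^2$.
\end{Proposition}

\begin{proof}
We first remove the non-resonant modes. Define $A_1$ by
\[
A=A_0+A_1+B\Bigl(\frac{Fe^{-2i\xi}}{4k^2}\Bigr),\qquad
A_0=B\Bigl(\frac1{2ik}\sum_m\chi_m(k)v_me^{2\pi imx-2i\xi}\Bigr).
\]
Let $q_0$ be the periodic function of mean zero with $q_0'=V/(2i)$, and put
\[
q(x,k)=-\frac14\sum_m\frac{1-\chi_m(k)}{\pi m-k}v_me^{2\pi imx},\qquad
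Q=\frac1k\Bigl(\diag(q_0,\bar q_0)+B(e^{-2i\xi}q)\Bigr).
\]
For $0<x<1$ one has $\sum_me^{2\pi imx}/(\pi m-k)=-e^{ik(2x-1)}/\sin k$, and the term containing $\chi_l$ cancels the pole at $k=\pi l$. So $q$ is the convolution of $V$ with a kernel that is bounded together with its first two $k$-derivatives, uniformly in $k$. In particular $Q=O(1/k)$. By construction $Q'=A_1+k'Q_k$, where $Q_k$ is the $k$-derivative at fixed $x$ and $\xi$. Thus $\mathbf w=(1+Q)^{-1}\mathbf u$ satisfies
\[
\mathbf w'=\bigl(A_0+A_2+O(k^{-3}(1+|V|))\bigr)\mathbf w,
\]
\[
A_2=A_1Q+[A_0,Q]+B\Bigl(\frac{Fe^{-2i\xi}}{4k^2}(1-2\partial_kq)\Bigr).
\]
The first row of $A_2$ has the form $k^{-2}(f_1,e^{-2i\xi}f_2)$, where $f_j(x,k)$ is periodic in $x$ and $|f_j|+|\partial_kf_j|\le C(1+|V(x)|)$. By (\ref{vdc}), the integral of the second entry over $\cC_l$ is $O(l^{-3/2})$. In the integral of the first entry we may replace $f_1$ by its mean over a period, with error $O(l^{-2})$. Since $q_0q_0'$ has mean zero, Parseval's identity shows that this mean is
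\[
\frac i8\sum_m\frac{(1-\chi_m)^2+2\chi_m(1-\chi_m)}{\pi m-k}\,|v_m|^2 .
\]
Hence $\sigma_l=O(1/l)$ and
\be\label{A2}
\int_{\cC_l}A_2=\frac{i\sigma_l}F\diag(1,-1)+O(l^{-3/2}),\qquad \int_{\cC_l}\|A_2\|=O(1/l).
\ee

Next we solve the resonant equation. By (\ref{phase}), $A_0\,dx=B(a(\tau))\,d\tau$ on $\cC_l$, where
\[
a(\tau)=\frac{v_l}{iF}\,\chi(\tau)\,e^{i\Phi_l-2\pi il\tau^2/F}.
\]
For $\tau\le0$ the primitive $P(\tau)=\int_{-1}^\tau B(a)$ is $O((\sqrt l+l|\tau|)^{-1})$. Write the propagator of $A_0$ as $(1+P)S$. Then $dS/d\tau=(1+P)^{-1}B(a)PS$, so the propagator is
\[
1+P(\tau)+\int_{-1}^\tau B(a)P+O(l^{-3/2}\ln l),
\]
and the integral is $O(l^{-1}\ln l)$. The same argument applies to $\tau\ge0$, starting from the right end. Multiplying the two halves, we see that the propagator of $A_0$ across $\cC_l$ equals its second order Dyson polynomial up to $O(l^{-3/2}\ln l)$. The first order term is $B(\alpha)$, where by stationary phase
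\[
\alpha=\int a\,d\tau=\frac{v_l}{\sqrt{2Fl}}\,e^{i\Phi_l-3\pi i/4}+O(l^{-2}).
\]
The second order term is diagonal, with first entry $\iint_{\tau'<\tau}a(\tau)\overline{a(\tau')}$. Since $a$ is even, this entry is real, so it equals $|\alpha|^2/2$. The propagator is therefore $\exp B(\alpha)+O(l^{-3/2}\ln l)$.

On subintervals of $\cC_l$ the propagator of $A_0$ is $1+O(l^{-1/2})$. Duhamel's formula and (\ref{A2}) now give (\ref{Ml}) and (\ref{step}), with $w_l$ the value of $w$ at the left end of $\cC_l$. Multiplying $w_l$ by $\det(1+Q)^{1/2}=1+O(l^{-2})$ puts $\cM_l$ into $SU(1,1)$. When the mollification is removed, $v_l$ and $\sigma_l$ converge, and the maps $\psi\mapsto w_l$ converge along a diagonal subsequence.
\end{proof}

We now absorb the diagonal factors. Put
\[
\beta=\frac1F,\qquad \eta=-\frac{2\pi E}F,\qquad z=e^{i\eta},\qquad
\omega_l=\frac23\pi^3l^3-2\sum_{j<l}\sigma_j .
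\]
After multiplying $w_l$ by $\exp(3\pi i/8-i\beta\sum_{j<l}\sigma_j)$, the transfer matrix across $\cC_l$ is an element of $SU(1,1)$ of the form
\be\label{modelM}
M_l+O(l^{-5/4}),\qquad M_l=\exp B(\alpha_lz^l),\qquad
\alpha_l=\sqrt{\frac\beta{2l}}\,v_l\,e^{i\beta\omega_l}.
\ee
The transmission amplitude of $M_l$ is $t_l=1/\cosh|\alpha_l|$. Replacing $V$ by $V+W$ with $W\in\cW$ changes $v_l$ and, by (\ref{sigma}), $\sigma_l$ by $O(l^{-2})$. So \emph{(\ref{modelM}) holds for every potential $V+W$ with the same matrices $M_l$}. Only the error terms depend on $W$.

\section{The Lyapunov Exponent}\label{growth}

We begin with a standard fact about products of such matrices.

\begin{Lemma}\label{affine}
Let $G_1,\dots,G_n\in SU(1,1)$, and let $(a,c)^T$ be the first column of
\[
\diag(1,z_n)G_n\cdots\diag(1,z_1)G_1 .
\]
On the closed unit polydisc, $|c|<|a|$ and $|a|\ge1$. Moreover $a(0)=\prod(G_l)_{11}$, and for $0\le r_l\le1$
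\be\label{damp}
|a(r_1z_1,\dots,r_nz_n)|\ge r_1\cdots r_n\,|a(z_1,\dots,z_n)| .
\ee
\end{Lemma}

\begin{proof}
Each factor preserves the cone $|c|<|a|$, so $a$ has no zeros. On the torus $|a|^2-|c|^2=1$, and the maximum principle for $1/a$ gives $|a|\ge1$. As a function of one $z_l$, $a$ is a multiple of $1-\zeta z_l$ with $|\zeta|<1$. Apply $|1-r\zeta z_l|\ge r|1-\zeta z_l|$ to one variable at a time.
\end{proof}

In this section $\beta$ is uniformly distributed on a compact interval in $(0,\infty)$ and $z$ is independent and uniform on the unit circle. The symbols $\PP$, $\E$ and $\|\cdot\|_q$ refer to this probability space. For large $l$ the second differences of $\omega_l$ exceed one. We set $\alpha_l=0$ for the finitely many earlier indices. For an interval $I=[p,p']$ of integers let $T_I=M_{p'}\cdots M_p$ and
\[
\mu(I)=\sum_{l\in I}\frac{|v_l|^2}l,\qquad X_I=\sum_{l\in I}\alpha_lz^l,\qquad
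Z_I=\sum_{l,l'\in I,\ l'<l}\alpha_l\bar\alpha_{l'}z^{l-l'} .
\]
The second order Taylor polynomial of $T_I$ in the amplitudes is
\[
S_I=1+B(X_I)+\diag(Z_I,\bar Z_I)+\tfrac12\sum_{l\in I}|\alpha_l|^2 .
\]
For fixed $h\ge1$ the frequencies $\omega_{l+h}-\omega_l$ that occur in $Z_I$ are separated by at least one. By the mean value theorem for exponential sums with separated frequencies,
\be\label{sieve}
\E\Bigl|\sum_{l,l+h\in I}\alpha_{l+h}\bar\alpha_l\Bigr|^2\le C\sum_{l,l+h\in I}\frac{|v_{l+h}|^2}{l+h}\,\frac{|v_l|^2}l .
\ee
This is the only use of the cubic phases in this section. Put $s(I)=(\mu(I)+|Z_I|)^{1/2}$. Summing (\ref{sieve}) over $h$, and using $|X_I|^2=\sum_I|\alpha_l|^2+2\,\mathrm{Re}\,Z_I$, we find
\be\label{fourth}
\|s(I)\|_4\le C\mu(I)^{1/2},\qquad |X_I|\le Cs(I).
\ee
In the next two lemmas $\mu(I)$ is bounded, and the constants depend on the bound.

\begin{Lemma}\label{sewing}
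Let $\cL(I)=\max_N\ln\|T_{I\cap[1,N]}\|$. Then $\|\cL(I)\|_{3/2}\le C$. Moreover, there are a small constant $c>0$ and a random variable $\Omega(I)\ge s(I)^3$ such that
\begin{enumerate}[\upshape (i)]
\item $\|\Omega(I)\|_{4/3}\le C\mu(I)^{3/2}$,
\item $\|T_I-S_I\|\le C\Omega(I)$ whenever $\Omega(I)\le c$,
\item $\E\bigl((1+\cL(I))\,1_{\Omega(I)>c}\bigr)\le C\mu(I)^2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Split $I$ into three consecutive pieces $I'$, $\{l\}$, $I''$ with $\mu(I'),\mu(I'')\le\mu(I)/2$, discarding empty pieces. Repeat this until only single points remain. In the resulting tree, the nodes at depth $d$ are disjoint, there are at most $3\cdot2^d$ of them, and each has $\mu(J)\le2^{1-d}\mu(I)$. Define recursively
\[
\Omega(J)=s(J)^3+2^{1/4}\sum_{J'\ \mathrm{child\ of}\ J}\Omega(J').
\]
By (\ref{fourth}), $\|\Omega(I)\|_{4/3}\le C\sum_d2^{d/4}2^{-d/2}\mu(I)^{3/2}$. This is (i), and it holds for every node.

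Call $J$ good if $\Omega(J)\le c$. Children of good nodes are good. We prove $\|T_J-S_J\|\le K\Omega(J)$ for good nodes by induction. For points it is Taylor's formula. The ordered product of the $S_{J'}$ over the children of $J$ agrees with $S_J$ to second order, so it differs from $S_J$ by at most $C\sum s(J')^3$. Hence
\[
\|T_J-S_J\|\le\bigl(K(1+Cc^{1/3}+Kc)^2+C\bigr)\sum_{J'}\Omega(J').
\]
The prefactor is at most $2^{1/4}K$ if we choose first $K$ large and then $c$ small. This proves (ii).

An initial segment of a good node $J$ is a union of nodes, at most two at each depth $d$ below $J$. Each of these has $\Omega\le2^{-d/4}c$, so its matrix has norm at most $1+C2^{-d/12}$. Thus $\cL(J)\le C$. Let $n$ be the number of bad nodes. Then $I$ is a disjoint union of at most $1+3n$ nodes which are good or single points, so $\cL(I)\le C(1+n)$. By (i), $\PP(J\mbox{ is bad})\le C\mu(J)^2$. The number $n_d\le3\cdot2^d$ of bad nodes at depth $d$ therefore satisfies
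\[
\E\,n_d\le C2^{-d}\mu(I)^2,\qquad \E\,n_d^{3/2}\le C2^{-d/2}.
\]
The second bound gives $\|\cL(I)\|_{3/2}\le C$. The first gives (iii), since $n\ge1$ if $I$ is bad.
\end{proof}

Let $a_N(z)$ be the upper left entry of $T_{[1,N]}$. It is the function $a$ of Lemma~\ref{affine} with $G_l=\exp B(\alpha_l)$ and all $z_l=z$. On the unit circle $|a_N|\le\|T_{[1,N]}\|\le2|a_N|$. For $I=[p,p']$ define
\[
Y_I=\ln|a_{p'}|-\ln|a_{p-1}|-\sum_{l\in I}\ln\cosh|\alpha_l| .
\]
This function is harmonic in the disc and vanishes at $z=0$. Let $P_M$ be the Poisson operator, $P_Mf(z)=f(e^{-1/M}z)$ for harmonic $f$. The next lemma says that $Y_I$ lives essentially at frequencies between $p$ and $p'$.

\begin{Lemma}\label{frequency}
We have $\|Y_I\|_{3/2}\le C$ and $\|Y_I-P_MY_I\|_1\le4p'/M$. If $1\le M\le p$, then $\|P_MY_I\|_1\le C(M/p)^{1/6}$.
\end{Lemma}

\begin{proof}
On the unit circle,
\be\label{ratio}
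a_{p'}/a_{p-1}=(T_I)_{11}+z^{-p}(T_I)_{12}\,\zeta,
\ee
where $\zeta$ is the ratio $c/a$ of Lemma~\ref{affine} for the first $p-1$ factors. It is analytic in the disc, and $|\zeta|<1$. Therefore $|Y_I|\le\cL(I)+C$, which gives the first claim. By (\ref{damp}), $P_M\ln|a_N|-\ln|a_N|\ge-N/M$. The left side has mean zero, so its $L^1$ norm is at most $2N/M$. This gives the second claim.

Let $G=z^{-p}X_I\zeta$, which is analytic in the disc. If $\Omega(I)\le c$, we expand the logarithm of (\ref{ratio}) and obtain
\[
Y_I=\mathrm{Re}\bigl(Z_I+G-\tfrac12G^2\bigr)+O(\Omega(I)).
\]
On the complementary event we use Lemma~\ref{sewing}(iii), (\ref{fourth}) and the Schwarz inequality. Altogether,
\[
\bigl\|Y_I-\mathrm{Re}\bigl(Z_I+G-\tfrac12G^2\bigr)\bigr\|_1\le C\mu(I)^{3/2}.
\]
Since $|v_l|^2/l\le C/p$ on $I$, Parseval's identity and (\ref{sieve}) give
\[
\|P_MG\|_2^2+\|P_MZ_I\|_2^2\le\frac Cp\sum_{h\ge0}e^{-2h/M}\le\frac{CM}p .
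\]
By analyticity $P_M(G^2)=(P_MG)^2$. Thus $\|P_MY_I\|_1\le C\mu(I)^{3/2}+C(M/p)^{1/2}$.

Finally, $Y_I$ is additive in $I$. With $\delta=(M/p)^{1/3}$, split $I$ into $O(1/\delta)$ intervals $J$ with $\mu(J)\le C\delta$, and apply the last bound to each. The sum is $O(\delta^{1/2})$.
\end{proof}

Suppose that $V\notin H^{-1/2}$, and let $\mu_0=3\|V\|^2$. Let $N_0=1$, let $N_j$ be the least integer with $\mu([1,N_j))\ge j\mu_0$, and put $I_j=[N_j,N_{j+1})$. Since $|v_l|\le\|V\|$, we have $\mu(I_j)\le2\mu_0$ and $N_{j+1}\ge2N_j$.

\begin{Proposition}\label{lln}
Almost surely, $\cL(I_j)=o(j)$ and $j^{-1}\ln\|T_{[1,N_j)}\|\to\gamma:=\beta\mu_0/4$.
\end{Proposition}

\begin{proof}
The first claim follows from $\|\cL(I_j)\|_{3/2}\le C$ and the Borel--Cantelli lemma. Since $\sum_{l<N_j}\ln\cosh|\alpha_l|=\gamma j+O(1)$, it remains to show that $\sum_{j<n}Y_{I_j}=o(n)$.

Let $\Delta_i$ be the Fourier projection in $z$ onto the frequencies $N_i\le|h|<N_{i+1}$. If $i<j$ and $M=N_{i+1}$, then $\Delta_i$ is the product of $P_M$ and a Fourier multiplier of uniformly bounded variation. If $i>j$ and $M=N_i$, the same holds with $1-P_M$ in place of $P_M$. Such multipliers, and $\Delta_i$ itself, are uniformly bounded on $L^{4/3}$. Interpolating between the $L^1$ and $L^{3/2}$ bounds of Lemma~\ref{frequency}, we get
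\[
\|\Delta_iY_{I_j}\|_{4/3}\le C2^{-c|i-j|}
\]
for some $c>0$. For $f$ of mean zero in $z$, the Littlewood--Paley inequality for the lacunary sequence $N_i$ \cite[Ch.~XV]{zy} implies $\|f\|_{4/3}^{4/3}\le C\sum_i\|\Delta_if\|_{4/3}^{4/3}$. Hence $\|\sum_{j<n}Y_{I_j}\|_{4/3}\le Cn^{3/4}$. It follows that
\[
\Bigl|\sum_{j<n^4}Y_{I_j}\Bigr|+\sum_{n^4\le j<(n+1)^4}|Y_{I_j}|
\]
has $L^{4/3}$ norm $O(n^3)$. By the Borel--Cantelli lemma it is almost surely $o(n^4)$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorems~\ref{lyap} and \ref{every}(i)}]
Null sets of $(\beta,z)$ correspond to null sets of $(F,E)$. The exceptional sets below are defined by the matrices $M_l$ alone, so they do not depend on $W$.

If $V\in H^{-1/2}$, apply Lemma~\ref{sewing} to $I=[1,N]$ and let $N\to\infty$. Almost surely $T_{[1,N]}$ is bounded, and so is its inverse. The errors in (\ref{modelM}) are summable, which gives part (i) of Theorem~\ref{lyap}.

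Now let $V\notin H^{-1/2}$, and fix a point at which Proposition~\ref{lln} holds. We have to pass from the $M_l$ to the true transfer matrices, and do so by a standard stability argument, cf.\ \cite{ru}. Identify $SU(1,1)$ with $SL(2,\R)$. By the deterministic Oseledets theorem \cite{ru}, the recursion $y_{j+1}=T_{I_j}y_j$ has solutions with $|y_j^\pm|=e^{\pm\gamma j+o(j)}$. Their Wronskian is constant, so the propagator $\Pi(j,i)$ from step $i$ to step $j$ satisfies
\be\label{dich}
\|\Pi(j,i)\|\le C_\epsilon\, e^{\gamma|j-i|+\epsilon\max(i,j)}\qquad\mbox{for every }\epsilon>0 .
\ee
The errors in (\ref{modelM}) sum to $O(2^{-j/4})$ over $I_j$, and $\cL(I_j)=o(j)$. So the true transfer matrix across $I_j$ is $T_{I_j}+D_j$ with $D_j=O(2^{-j/5})$, and its partial products have norm $e^{o(j)}$. For small $\epsilon$ and large $j_0$, the equation
\[
y_j=y_j^--\sum_{i\ge j}\Pi(j,i+1)D_iy_i,\qquad j\ge j_0,
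\]
is solved by contraction in the norm $\sup_je^{(\gamma-\epsilon)j}|y_j|$. The result solves the true recursion, and $|y_j-y_j^-|=o(|y_j^-|)$. Duhamel's formula in the forward direction and (\ref{dich}) show that every solution of the true recursion is at most $e^{\gamma j+o(j)}$. Constancy of the Wronskian gives the matching lower bound for solutions independent of $y$. For $x\in\cC_l$ with $l\in I_j$ we have $\Gamma(x)=\gamma j+O(1)$ and $R_\psi(x)\asymp|w_l|$. This proves part (ii).

In case (i) there is no subordinate solution, and in case (ii) there is one. Theorem~\ref{every}(i) thus follows from Theorem~\ref{sub}(i).
\end{proof}

\section{Absence of Eigenvalues}\label{noeig}

Eigenvalues could lie in the exceptional set $\cN_F$, so Theorem~\ref{every}(ii) needs a separate argument. Suppose that $H(F,V)$ has an eigenvalue for a set of positive measure of fields in an interval $[F_1,F_2]$ with $F_1>\Lambda/2$. The triples $(F,E,\psi)$ with $\psi$ a normalized real eigenfunction form a closed subset of $[F_1,F_2]\times\R\times L^2(\R)$. By von Neumann's selection theorem and Lusin's theorem, there is a compact set $K$ of positive measure on which we can choose $E$ and $\psi$ as continuous functions of $\beta=1/F$. Then $\eta$ and the $p_l>0$ are continuous functions on $K$ as well.

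\begin{Lemma}\label{holder}
Uniformly on $K$, $|\eta(\beta)-\eta(\tilde\beta)|=o(|\beta-\tilde\beta|^{1/3})$ as $|\beta-\tilde\beta|\to0$.
\end{Lemma}

\begin{proof}
For the two eigenfunctions $\psi$ and $\tilde\psi$,
\[
(E-\tilde E)\int_{-\infty}^X\psi\tilde\psi+(F-\tilde F)\int_{-\infty}^Xx\psi\tilde\psi=(\psi\tilde\psi'-\psi'\tilde\psi)(X).
\]
By compactness, the $L^2$ tails of the eigenfunctions tend to zero uniformly. Let $M=|F-\tilde F|^{-1/3}$ and $X\in[M^2,2M^2]$. The first integral tends to one, and the second is $o(M^2)$. The right side is at most $C(|u(X)|^2+|\tilde u(X)|^2)$. By Lemma~\ref{cell}, its mean over $X$ is $o(1/M)$. Hence $|E-\tilde E|=o(1/M)$.
\end{proof}

Let $R$ be a large integer, to be fixed at the end. In the rest of this section the constants $C$ do not depend on $R$, and $o(1)$ refers to $N\to\infty$ at fixed $R$. Replacing $K$ by a compact subset of positive measure and small diameter, we may assume that
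\be\label{hoeld}
|\eta(\beta)-\eta(\tilde\beta)|\le R^{-3}|\beta-\tilde\beta|^{1/3}.
\ee
Extend $\eta$ to $\R$ so that (\ref{hoeld}) still holds.

Let $N<N'\le RN$, and let $\beta_0$ be within distance $N^{-3/4}$ of $K$. We freeze the amplitudes at $\beta_0$ and make the phases complex. For $N\le l<N'$ put
\[
G_l=\exp B\Bigl(\sqrt{\beta_0/(2l)}\,v_l\Bigr),\qquad z_l=\exp i\bigl(\beta(\omega_{l+1}-\omega_l)+\eta\bigr),
\]
and let $U(\beta,\eta)=\ln|a|$ with $a$ as in Lemma~\ref{affine}. For large $N$ we have $\omega_{l+1}-\omega_l\ge N^2$. So $U$ is non-negative, bounded and pluriharmonic in the region $|\mathrm{Im}\,\eta|\le N^2\,\mathrm{Im}\,\beta$. Put $y_0=(RN)^{-3}$.

\begin{Lemma}\label{compare}
If $\beta\in K$ and $|\beta-\beta_0|\le N^{-3/4}$, then
\[
\tfrac12\ln^+(p_N/p_{N'})\le(1+o(1))\,U(\beta+iy_0,\eta(\beta))+C .
\]
\end{Lemma}

\begin{proof}
Take the $z_l$ at the real point $(\beta,\eta(\beta))$. By (\ref{modelM}), the true transfer matrix from cell $N$ to cell $N'$ equals, up to diagonal unitary factors, the product of the matrices $\diag(1,z_l)(G_l+D_l)$. Here $G_l+D_l\in SU(1,1)$ and $D_l=O(N^{-5/4})$. Put $\kappa_l=y_0(\omega_{l+1}-\omega_l)$, so that $\kappa_l\ge R^{-3}/N$ and $\sum\kappa_l\le C$. For $s\in\C$ let $h(s)$ be the logarithm of the modulus of the upper left entry of the product of the matrices
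\[
\diag\bigl(e^{\kappa_l/2},e^{-\kappa_l/2}z_l\bigr)(G_l+sD_l).
\]
Then $h(0)=U(\beta+iy_0,\eta(\beta))+\frac12\sum\kappa_l$. By (\ref{damp}) and $p_l\asymp|w_l|^2$, the left side of the claim is at most $h(1)+C$.

Consider the form $|y_1|^2-|y_2|^2$ on $\C^2$. The diagonal factor increases it by at least $\frac12\kappa_l|y|^2$. For $|s|\le N^{1/4}$, the factor $G_l+sD_l$ is close to the identity and decreases the form by at most $C|s|N^{-5/4}|y|^2$. So $h$ is harmonic and non-negative in a disc $|s|\le cR^{-3}N^{1/4}$. Harnack's inequality gives $h(1)\le(1+o(1))h(0)$.
\end{proof}

\begin{Lemma}\label{harnack}
With the weight $\varpi(s)=\frac N2e^{-N|s|}$, we have for large $N$
\[
\int_\R U(\beta+iy_0,\eta(\beta))\,\varpi(\beta-\beta_0)\,d\beta\le\frac\Lambda{4F_1}\ln R+C .
\]
\end{Lemma}

\begin{proof}
Let $\Psi(y)$ be this integral with $y$ in place of $y_0$, and let $\pi_y$ be the Poisson kernel of the upper half-plane. Then
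\[
U(\beta+2iy,\eta(\beta))=\int U(\beta'+iy,\eta(\beta))\,\pi_y(\beta-\beta')\,d\beta' .
\]
Harnack's inequality in the strip $|\mathrm{Im}\,\eta|<N^2y$ and (\ref{hoeld}) give
\[
U(\beta'+iy,\eta(\beta))\ge U(\beta'+iy,\eta(\beta'))\exp\Bigl(-\frac{C|\beta-\beta'|^{1/3}}{R^3N^2y}\Bigr).
\]
Also $\varpi(\beta-\beta_0)\ge\varpi(\beta'-\beta_0)e^{-N|\beta-\beta'|}$. Since $1-e^{-s}\le\min(s,s^{1/3})$ and $\int|s|^{1/3}\pi_y(s)\,ds\le Cy^{1/3}$, we obtain
\[
\Psi(2y)\ge\bigl(1-C(Ny)^{1/3}-CR^{-3}N^{-2}y^{-2/3}\bigr)\Psi(y).
\]
Iterate this from $y_0$ up to the first $y_1=2^ny_0\ge N^{-3/2}$. The losses sum to at most $CN^{-1/6}+C/R$. At height $y_1$ all $|z_l|\le e^{-\sqrt N}$. By Harnack's inequality in the polydisc, Lemma~\ref{affine} and (\ref{wiener}),
\[
\Psi(y_1)\le(1+o(1))\ln a(0)\le(1+o(1))\frac{\beta_0}4\sum_{N\le l<RN}\frac{|v_l|^2}l\le\frac\Lambda{4F_1}\ln R+o(1).
\]
Since $R^{-1}\ln R$ is bounded, the claim follows.
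\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{every}(ii)}]
Combine the last two lemmas and integrate over $\beta_0$ in the $N^{-3/4}$-neighborhood of $K$. Its measure tends to $|K|$, and the mass of $\varpi$ on $[-N^{-3/4},N^{-3/4}]$ tends to one. Hence, for large $N$ and $N<N'\le RN$,
\[
\frac1{|K|}\int_K\ln\frac{p_N}{p_{N'}}\,d\beta\le\frac\Lambda{2F_1}\ln R+C .
\]
Choose $\theta\in(\frac\Lambda{2F_1},1)$, and fix $R$ so large that the right side is at most $\theta\ln R$. Iteration gives $|K|^{-1}\int_K\ln p_N\ge-\theta\ln N-O(1)$. By Jensen's inequality $\int_Kp_N\,d\beta\ge cN^{-\theta}$ with $c>0$. This contradicts $\sum_Np_N\le1$.
\end{proof}

\section{Spectral Averaging}\label{average}

It remains to show that, for almost every $W$, the spectral measure gives no weight to $\cN_F$. We show that an energy can stay in a fixed null set only if it does not move to first order under any periodic perturbation of mean zero. We then rule this out.

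In this section $F$ is fixed and $E$ lies in a compact interval $J$. Let $\vartheta$ be smooth and non-increasing, equal to one on $(-\infty,1]$ and to zero on $[2,\infty)$, and put $\vartheta_n(x)=\vartheta(2^{-n}x)$. We call $\psi_E$ \emph{flat} if $\sum_{l_0\le l\le N}p_l=O(N^{5/4})$ and
\be\label{flat}
\lim_{n\to\infty}\int\vartheta_n\,e^{-2\pi imx}\psi_E^2\,dx=0\qquad\mbox{for all }m\ge1 .
\ee
We first estimate such integrals away from the resonance. Put
\[
d(x)=|Fx+E-\pi^2m^2|,\qquad \mathcal K(l,m)=\frac{1+\sqrt l/m}{|l^2-m^2|+m}.
\]

\begin{Lemma}\label{nonres}
Let $\psi$ be a solution for a potential as in Lemma~\ref{cell}. Let $\varphi$ be smooth with compact support in $\bigcup_{l\ge l_0}\cC_l$. Suppose that on this support $d\ge cm$ and $|\varphi^{(j)}|\le Cd^{-j}$ for $0\le j\le3$. Then
\be\label{nr}
\Bigl|\int\varphi\,e^{-2\pi imx}\psi^2\,dx\Bigr|\le C\sum_l\mathcal K(l,m)\,p_l ,
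\ee
where the sum runs over the cells that meet the support. If $\psi=\psi_E$ and $m$ is large, the support may extend to $-\infty$, provided that $C_\psi m^{-2}$ is added on the right.
\end{Lemma}

\begin{proof}
Write $V$ for the full potential and $k^2=Fx+E$. We have $(\psi^2)''=2\psi'^2+2(V-k^2)\psi^2$ and $(\psi'^2)'=(V-k^2)(\psi^2)'$. Integration by parts gives, for any test function $h$,
\be\label{third}
\int\bigl(\tfrac12h'''+2k^2h'+Fh\bigr)\psi^2\,dx=\int h'\psi^2\,dV-\int h\,(\psi^2)'\,dV .
\ee
Take $h=fe^{-2\pi imx}$ with $f=i\varphi/(4\pi m(k^2-\pi^2m^2))$. Then $|f^{(j)}|\le Cm^{-1}d^{-1-j}$, and the bracket on the left equals
\[
e^{-2\pi imx}\bigl(\varphi+(2k^2-6\pi^2m^2)f'+Ff-3\pi imf''+\tfrac12f'''\bigr).
\]
Since $|k^2|+m^2\le Cmd$, all terms after $\varphi$ are $O(1/d)$. So is $h'$. On the part of the support in $\cC_l$ we have $d\asymp|l^2-m^2|+m$ and $\psi^2\le Cp_l/l$. These terms therefore contribute at most $C\mathcal K(l,m)p_l$.

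In the last integral of (\ref{third}) we use (\ref{square}). Replacing $u$ by a constant on $\cC_l$ costs $C\sqrt l\,p_l\sup_{\cC_l}|f|$, by Lemma~\ref{cell}. What remains is $O(\mathcal K(l,m)p_l)$ by (\ref{vdc}), with $e^{-2\pi imx}$ absorbed into the periodic measure. Finally, to the left of the cells $d\ge cm^2$ for large $m$, and $\psi_E$, $\psi_E'$ decay exponentially.
\end{proof}

\begin{Proposition}\label{birman}
Let $\cN$ be a Borel set of Lebesgue measure zero, and let $\rho$ be the spectral measure of $H(F,V+W)$ with $W$ as in (\ref{W}). Almost surely, $\psi_E$ is flat for $\rho$-almost every $E\in\cN$.
\end{Proposition}

\begin{proof}
Let $g$ be one of the functions $\cos2\pi mx$, $\sin2\pi mx$. We fix all other coefficients of $W$ and include them in $V$. Let $\rho_t$ be the spectral measure of $H(F,V+tg)$, where $t\in[t_0,t_1]$. For large $K<n$ and $s,t\in[t_0,t_1]$, let $H_{s,t}$ be the Dirichlet operator on $[-2^{n+3},2^{n+3}]$ with field $F$ and potential
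\[
V+s\,g\vartheta_K+t\,g(\vartheta_n-\vartheta_K).
\]

We need a bound on the local density of states. Let $\phi$ be a complex solution at the energy $i$. By Gronwall's inequality, $|\phi|^2+|\phi'|^2/(Fx)$ changes by a bounded factor over the interval $[x,x+\sqrt x]$. Its size is comparable to the mean of $|\phi|^2$ over unit subintervals, since $\phi$ oscillates rapidly. Therefore the Weyl function of the region to the right of $x$ satisfies
\[
\mathrm{Im}\,m_+(x,i)\ge|\phi(x)|^{-2}\int_x^{x+\sqrt x}|\phi|^2\ge c\sqrt x ,
\]
where now $\phi$ is the Weyl solution. The diagonal Green function $-1/(m_++m_-)$ is thus $O(x^{-1/2})$, and so is the kernel of the spectral projection onto $J$:
\be\label{ldos}
1_J(H_{s,t})(x,x)\le Cx^{-1/2}\quad(x_0\le x\le2^{n+2}),\qquad
\int_J\psi_E(x)^2\,d\rho_t\le Cx^{-1/2}\quad(x\ge x_0).
\ee
By the Agmon estimate, these kernels are $O(e^{-|x|})$ for $x\le x_0$. All constants are independent of $K$, $n$, $s$ and $t$. Integrating (\ref{ldos}) against $x^{-5/8}$ shows that the growth condition in the definition of flatness holds almost everywhere.

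Now apply Lemma~\ref{nonres} with $m$ fixed and $\varphi=\vartheta_{j+1}-\vartheta_j$. For large $j$ and every solution with $E\in J$,
\[
\Bigl|\int g(\vartheta_{j+1}-\vartheta_j)\psi^2\,dx\Bigr|\le C2^{-3j/4}\int_{2^{j-1}}^{2^{j+3}}\psi^2\,dx .
\]
By (\ref{ldos}), the integral of the right side against the spectral measure on $J$ is $O(2^{-j/4})$. Hence $D(E)=\lim_j\int g\vartheta_j\psi_E^2\,dx$ exists $\rho_t$-almost everywhere and in $L^1(J,\rho_t)$, with error $O(2^{-j/4})$ in that norm. In the same way, for continuous real $f$ supported in $J$ with $|f|\le1$,
\be\label{far}
\bigl|\tr\bigl(g(\vartheta_n-\vartheta_K)f(H_{s,t})\bigr)\bigr|\le C2^{-K/4}.
\ee

Let $N_{s,t}(E)$ be the eigenvalue counting function of $H_{s,t}$, and put $\Xi(s,t)=-\int f(E)N_{s,t}(E)\,dE$. First order perturbation theory gives
\[
\partial_s\Xi=\tr\bigl(g\vartheta_Kf(H_{s,t})\bigr),\qquad
\partial_t\Xi=\tr\bigl(g(\vartheta_n-\vartheta_K)f(H_{s,t})\bigr).
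\]
A Dirichlet condition at $x=2^{K+1}$ changes $N_{s,t}$ by at most one. The right part of the decoupled operator does not depend on $s$, and the left part has at most $C_K$ eigenvalues below $\max J$. Thus $|\Xi(t_1,t_0)-\Xi(t_0,t_0)|\le C_K\int|f|$. Compare the diagonal path from $(t_0,t_0)$ to $(t_1,t_1)$ with the path through $(t_1,t_0)$, and use (\ref{far}) on both. This gives
\[
\Bigl|\int_{t_0}^{t_1}\tr\bigl(g\vartheta_Kf(H_{t,t})\bigr)\,dt\Bigr|\le C_K\int|f|\,dE+C2^{-K/4}.
\]
Let $n\to\infty$. In the limit point case the kernels of $f(H_{t,t})$ converge pointwise to that of $f(H(F,V+tg))$, and they are dominated by the bounds above. Therefore
\[
\Bigl|\int_{t_0}^{t_1}\int fD\,d\rho_t\,dt\Bigr|\le C_K\int|f|\,dE+C2^{-K/4}
\]
for every large $K$. So the signed measure $\int_{t_0}^{t_1}(D\rho_t)\,dt$ is absolutely continuous.

It follows that $\int_{t_0}^{t_1}\int_{\cN\cap J'}D\,d\rho_t\,dt=0$ for all $t_0<t_1$ and all bounded intervals $J'$ with rational endpoints. Hence, for almost every $t$, $D=0$ holds $\rho_t$-almost everywhere on $\cN$. The coefficient of $g$ has an absolutely continuous distribution, and there are countably many $g$. Fubini's theorem gives (\ref{flat}).
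\end{proof}

\begin{Proposition}\label{noflat}
Every flat solution is square integrable. If $\Lambda>0$ and $F/\pi^2$ is irrational, there are no flat solutions.
\end{Proposition}

\begin{proof}
Let $m$ be large, and split the integral in (\ref{flat}) with the cutoff $\varphi_m=\chi(k-\pi m)$, which is supported in $\cC_m$. By (\ref{square}), the resonant part is
\[
\frac2F\int\chi(k-\pi m)\,e^{-2\pi imx}\bigl(u^2e^{2i\xi}+2|u|^2+\bar u^2e^{-2i\xi}\bigr)\,dk .
\]
Using (\ref{step}), replace $u$ by $w_m$ for $k<\pi m$ and by $w_{m+1}=(1+O(m^{-1/2}))w_m$ for $k>\pi m$. The last two terms have non-stationary phases. For the first we use (\ref{phase}). The result is
\be\label{resonant}
\int\varphi_me^{-2\pi imx}\psi^2\,dx=e^{i\pi/4}\sqrt{\frac2{Fm}}\;w_m^2e^{-i\Phi_m}\bigl(1+O(m^{-1/4})\bigr).
\ee
Apply Lemma~\ref{nonres} to $\varphi=(1-\varphi_m)\vartheta_n$ and let $n\to\infty$. Flatness gives
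\be\label{boot}
p_m\le Cm^{1/2}\Bigl(m^{-2}+\sum_l\mathcal K(l,m)p_l\Bigr).
\ee
The sum of $\mathcal K(l,m)$ over $N\le m\le2N$ is $O(N^{-1}\ln N)$ for $l\le4N$, and $O(Nl^{-2}+l^{-3/2})$ for $l>4N$. So if $\sum_{l\le N}p_l=O(N^s)$ with $0<s<3/2$, then
\[
\sum_{N\le m\le2N}p_m=O(N^{s-1/2}\ln N).
\]
Starting from $s=5/4$, three such steps give $\sum p_l<\infty$. This is the first claim.

Given this, (\ref{boot}) improves a bound $p_l=O(l^{-s})$ with $s\ge0$ to $p_m=O(m^{-3/2}+m^{-s-1/2}\ln m)$. Hence $p_m=O(m^{-3/2})$, and
\[
m^2\sum_{l>L}\mathcal K(l,m)p_l\le CL^{-1/2}+Cm^{-1/2}\ln m .
\]
Now return to (\ref{third}). For fixed $L$, the half-line to the left of $\cC_{L+1}$ contributes $O(m^{-3})$ to all error terms except $\int h'\psi^2\,dV$. On this half-line
\[
h'=-\frac{e^{-2\pi imx}}{2\pi^2m^2}+O\bigl((1+|x|)m^{-4}\bigr).
\]
Let $\nu$ be the image on $\R/\Z$ of the finite measure $\psi^2V$. Letting first $m$ and then $L$ tend to infinity, we find that the non-resonant part of (\ref{flat}) is $-(\hat\nu(m)+o(1))/(2\pi^2m^2)$. By (\ref{resonant}),
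\[
\hat\nu(m)=y_me^{-i\Phi_m}+o(1),
\]
where $y_m$ is a constant multiple of $m^{3/2}w_m^2$. The sequence $y_m$ is bounded, and $y_{m+1}-y_m\to0$.

The polynomial $\Phi_m/(2\pi)$ has the irrational leading coefficient $\pi^2/(3F)$. By Weyl's theorem, which is uniform in the lower coefficients, the Ces\`aro means of $\hat\nu(m)e^{2\pi imx}$ tend to zero for every $x$. So $\nu$ has no atoms. If $V$ has an atom at $x_*$, then $\psi$ must vanish on $x_*+\Z$. But $\psi=2k^{-1/2}|u|\cos(\xi+\arg u)$, the argument of the cosine increases by $k+o(1)$ over a unit interval, and the numbers $k(x_*+n)$ are dense modulo $\pi$. This is a contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{generic}}]
We claim that $\rho(\cN_F)=0$ for almost all $F$ and $W$. Apply Propositions~\ref{birman} and \ref{noflat} to the potential $V+W$ and the set $\cN_F$, which does not depend on $W$. If $\Lambda>0$, the claim follows at once. If $\Lambda=0$, the restriction of $\rho$ to $\cN_F$ is carried by eigenvalues. By Theorem~\ref{every}(ii) and Fubini's theorem, there are none for almost all $F$ and $W$. On the half-line, the claim holds because the average of the spectral measures over the boundary condition is absolutely continuous \cite{sw}.

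Thus Theorem~\ref{lyap} applies at $\rho$-almost every energy. If $V\in H^{-1/2}$, there is no subordinate solution at these energies, and $\rho$ is absolutely continuous. If $V\notin H^{-1/2}$, then $\rho$ is singular. By Theorem~\ref{sub}(i), $\psi_E$ is the decaying solution of Theorem~\ref{lyap}(ii) for $\rho$-almost every $E$, and in particular for every eigenvalue. By (\ref{wiener}) and Lemma~\ref{cell}, we have $p_l=l^{-\Lambda/(2F)+o(1)}$ for this solution, and $p_l=l^{\Lambda/(2F)+o(1)}$ for the others.

If $F<\Lambda/2$, then $\psi_E\in L^2(\R)$ for $\rho$-almost every $E$, and the spectrum is pure point. If $F>\Lambda/2$, Theorem~\ref{sub}(ii) applies with $d=1-\frac\Lambda{2F}>0$. In particular, $\rho$ has no atoms.
\end{proof}

\end{document}
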